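\documentclass{amsart}

\usepackage{amssymb,mathtools}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\level}{level}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\stmod}{stmod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\grade}{grade}
\newcommand{\Db}{\mathsf{D}^{b}}
\newcommand{\cT}{\mathsf{T}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\kos}[2]{{#1/\!\!/#2}}

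\title[Quadratic growth of Rouquier dimension]{Quadratic growth of the Rouquier dimension for modular group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every prime $p$, the Rouquier dimension of the stable module category of a finite group can grow quadratically in the $p$-rank. For groups whose Sylow subgroups have bounded nilpotency class this is the exact order of growth. The lower bounds known before, coming from the depth or the Krull dimension of cohomology, are linear in the $p$-rank. More generally, we show that a sequence of cohomology classes bounds the Rouquier dimension from below as soon as it is regular up to a degree proportional to its length.
\end{abstract}

\maketitle

\section*{Introduction}

When a graded-commutative ring acts on a triangulated category, its commutative algebra gives lower bounds for the Rouquier dimension. Bergh, Iyengar, Krause and Oppermann \cite{BIKO} obtain such a bound from Krull dimension, and Letz \cite{Letz} obtains one from depth; see also \cite{KLS,Mifune}. For a commutative noetherian regular ring the bound in \cite{Letz} is exact. It is natural to ask how close these bounds are to the truth for singular rings.

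The basic test case is the group algebra $kG$ of a finite group over a field of characteristic $p$, with the action of $H^*(G,k)$. By Quillen's theorem the Krull dimension of this ring is the $p$-rank $r$ of $G$, and one has
\[
\Rdim(\stmod kG)\geq r-1\,;
\]
see \cite{Rouquier:2006,Oppermann:2007,BIKO}. For elementary abelian $2$-groups equality holds \cite{Rouquier:2006}, and linear upper bounds are known for some other groups; see for example \cite{Bergh/Erdmann}. We show that in general the bound does not even have the right order of magnitude, and we find the right order when the nilpotency class is bounded.

\begin{introthm}\label{intro:main}
There is an absolute constant $r_0$ such that the following hold for every prime $p$ and every field $k$ of characteristic $p$.
\begin{enumerate}
\item For each $r\geq r_0$ there is a $p$-group $G$ of class two and $p$-rank $r$ with
\[
\Rdim(\stmod kG)\geq r^2/500\,.
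\]
\item If $G$ is a finite group of $p$-rank $r$ whose Sylow $p$-subgroups have class at most $c$, then
\[
\Rdim(\stmod kG)\leq \Rdim(\Db(kG))\leq 4(c+3^c)\,r^2\,.
\]
\end{enumerate}
\end{introthm}

Thus for each $c\geq2$ the largest Rouquier dimension that occurs in rank $r$ and class at most $c$ has order $r^2$, uniformly in $p$. Auslander's representation dimension of $kG$ is at least $\Rdim(\stmod kG)+2$ by \cite{Rouquier:2006}, so it is not bounded linearly in the $p$-rank either. The constants are not optimized. We do not know whether a quadratic upper bound holds without a hypothesis on the class.

A regular sequence in cohomology has length at most $r$, so the first part needs a different source of ghost maps. It turns out that regularity is only needed in low degrees.

\begin{introthm}\label{intro:general}
Let $G$ be a finite group scheme over a field $k$ of characteristic $p$, and $M\neq0$ a finite-dimensional $kG$-module. Let $x_0,\ldots,x_j\in H^e(G,k)$, where $j,e\geq1$ and $e$ is even if $p$ is odd. If this sequence is regular on $\Ext^*_{kG}(M,M)$ up to degree $3je$, then
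\[
\Rdim(\stmod kG)\geq j\,.
\]
\end{introthm}

This is Theorem~\ref{truncated_leq_Rdim}. The classes $x_i$ are allowed to be nilpotent, and $j$ can be far larger than the Krull dimension. As in \cite{Letz}, we first construct ghost maps on a Koszul object from arbitrary elements, and then use regularity to see that their composition is non-zero. In \cite{Letz} the ghost maps come from high powers of the elements, which are of no use for nilpotent classes. We move the Koszul object in a family instead and differentiate at a general point. The use of families is due to Oppermann \cite{Oppermann:2009}, following Rouquier \cite{Rouquier:2006} and Krause and Kussin \cite{Krause/Kussin}.

The groups in Theorem~\ref{intro:main} are a variant of Olshanskii's groups with many generators and small abelian subgroups \cite{Olshanskii}. The relations in their cohomology arise by applying Steenrod operations to the extension class, as in Quillen's calculation for extraspecial $2$-groups \cite{Quillen}. The degrees of these relations grow exponentially, so few of them are visible in the range that Theorem~\ref{intro:general} requires. For the upper bound we use truncations of the group algebra, as in Auslander's work on representation dimension, along a filtration in the style of Lazard \cite{Lazard}.

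\section{Rouquier dimension}

Throughout, $k$ is a field of characteristic $p>0$. Modules over a finite-dimensional algebra are finite-dimensional unless stated otherwise.

\subsection{Level and dimension}

Let $\cT$ be a triangulated category and $X\in\cT$. We write $\thick^1(X)$ for the summands of finite sums of shifts of $X$, and $\thick^n(X)$ for the summands of $n$-fold extensions of such objects. The \emph{level} $\level^X(M)$ is the least $n$ with $M\in\thick^n(X)$. The \emph{Rouquier dimension} \cite{Rouquier:2008} is
\[
\Rdim(\cT)\coloneqq\inf\{n \mid \cT=\thick^{n+1}(X)\text{ for some }X\in\cT\}\,.
\]

\subsection{Ghost maps}\label{sec:ghost}

A morphism $f$ is \emph{$X$-ghost} if $\Hom_\cT(X,\Sigma^nf)=0$ for all $n\in\BZ$. The ghost lemma says that $\level^X(M)>j$ whenever $M$ is the source of a non-zero composition of $j$ morphisms that are $X$-ghost; see \cite[Lemma~4.11]{Rouquier:2008}.

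\subsection{Change of category}\label{sec:dense}

Suppose $\cT\to\mathsf{U}$ is an exact functor such that every object of $\mathsf U$ is a summand of an object in the image. Then $\Rdim(\mathsf U)\leq\Rdim(\cT)$. We apply this to the following functors:
\begin{enumerate}
\item the quotient functor from the bounded derived category $\Db(kG)$ to the stable module category $\stmod kG$;
\item induction from a Sylow $p$-subgroup;
\item restriction from $G\times G'$ to $G$;
\item extension of scalars from a finite field to its algebraic closure.
\end{enumerate}
By the last item, we may assume that $k$ is infinite when proving lower bounds.

\section{Truncated regular sequences and Rouquier dimension}

In this section $G$ is a finite group scheme over $k$ with group algebra $kG$. We set $R\coloneqq H^*(G,k)$ if $p=2$, and let $R$ be the even part of this ring otherwise. Then $R$ acts centrally on $\Db(kG)$ and on $\stmod kG$. It is a finitely generated commutative $k$-algebra, and $\Ext^*_{kG}(M,N)$ is a finitely generated $R$-module for all modules $M,N$; see \cite{Friedlander/Suslin}. We fix a degree $e\geq 1$, even if $p$ is odd.

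\subsection{Koszul objects}

Truncating a projective resolution of $k$ gives a quasi-isomorphism $Q\to k$, where $Q=(\Omega^ek\to P_{e-1}\to\cdots\to P_0)$. Each $y\in R^e$ is represented by a chain map $\Sigma^{-e}Q\to k$, and we choose these representatives linearly in $y$. Let $K(y)$ be the cone of this map. There is an exact triangle
\[
\Sigma^{-e}k\xrightarrow{y}k\xrightarrow{\iota}K(y)\xrightarrow{\epsilon}\Sigma^{1-e}k\,.
\]
For a module $M$ and a sequence $\mathbf y=y_1,\ldots,y_j$ in $R^e$ we set
\[
\kos{M}{\mathbf y}\coloneqq M\otimes K(y_1)\otimes\cdots\otimes K(y_j)\,.
\]
Its cohomology lies in degrees $0,\ldots,j(e-1)$. For homogeneous $x\in R$, tensoring the maps $\epsilon$ and the maps $\iota$ gives a graded endomorphism
\[
\theta(x)\colon\ \kos{M}{\mathbf y}\xrightarrow{\epsilon}\Sigma^{j(1-e)}M\xrightarrow{x}\Sigma^{|x|+j(1-e)}M\xrightarrow{\iota}\Sigma^{|x|+j(1-e)}\kos{M}{\mathbf y}\,.
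\]
It depends $R$-linearly on $x$.

\subsection{Truncated regular sequences}

Let $N$ be a graded $R$-module. A sequence $\mathbf z=z_1,\ldots,z_m$ in $R^e$ is \emph{regular on $N$ up to degree $D$} if
\[
z_i\colon \bigl(N/(z_1,\ldots,z_{i-1})N\bigr)^{n-e}\to \bigl(N/(z_1,\ldots,z_{i-1})N\bigr)^{n}
\]
is injective for all $i$ and all $n\leq D$.

\begin{lemma}\label{truncated_basic}
Let $\mathbf z$ be a sequence in $R^e$.
\begin{enumerate}
\item If $N$ is finitely generated, then regularity of $\mathbf z$ on $N$ up to degree $D$ is preserved by invertible $k$-linear substitutions in $\mathbf z$.
\item Let $0\to N'\to N\to N''\to0$ be exact in degrees at most $D$. If $\mathbf z$ is regular on $N'$ and on $N''$ up to degree $D$, then it is so on $N$, and $N'/(\mathbf z)N'\to N/(\mathbf z)N$ is injective in degrees at most $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $h(-)$ for the Hilbert series in a variable $T$, and let $N_i$ be the kernel of $z_i$ on $N/(z_1,\ldots,z_{i-1})N$. Then
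\[
h(N/(\mathbf z)N)-(1-T^e)^mh(N)=\sum_{i=1}^m(1-T^e)^{m-i}\,T^e\,h(N_i)\,.
\]
The lowest terms of the non-zero summands have positive coefficients and cannot cancel. So $\mathbf z$ is regular up to degree $D$ if and only if the left side has no terms of degree at most $D$. This gives (1). Part (2) follows from the snake lemma by induction on $m$.
\end{proof}

The next lemma produces ghost maps without any hypothesis on the elements.

\begin{lemma}\label{generic_ghost}
Assume $k$ is infinite. Let $X$ and $M$ be modules and $x_0,\ldots,x_j\in R^e$. There is a point $a\in k^j$ such that, for $y_i=x_i-a_ix_0$, the morphism $\theta(x_0^j)$ on $\kos M{\mathbf y}$ is a composition of $j$ morphisms that are $X$-ghost in $\stmod kG$.
\end{lemma}
\begin{proof}
Let $A=k[\lambda_1,\ldots,\lambda_j]$. The differential of $K(y)$ is an affine function of $y$, so we can form the bounded complex
\[
L\coloneqq M\otimes K(x_1-\lambda_1x_0)\otimes_A\cdots\otimes_AK(x_j-\lambda_jx_0)
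\]
over $A\otimes kG$. Its terms have the form $A\otimes N$ with $N$ a finite-dimensional module. Its fiber $L_a$ at a point $a\in k^j$ is $\kos M{\mathbf y}$.

Let $T$ be a complete resolution of $X$ and set $C\coloneqq\Hom_{kG}(T,L)$. This is a complex of finitely generated free $A$-modules, and for each $A$-module $W$ of finite length one has
\begin{equation}\label{tate}
H^n(C\otimes_AW)=\Hom_{\stmod kG}(X,\Sigma^n(L\otimes_AW))\,.
\end{equation}
We claim that there is a non-zero $f\in A$ such that all differentials of $C_f$ have projective cokernel.

In large degrees, the cohomology of $C$ agrees with $\Ext^*_{kG}(X,L)$. This is a finitely generated module over $A\otimes R$, by induction on the length of $L$. By generic freeness there are $f\neq0$ and $n_0$ such that $H^n(C_f)$ is projective for all $n\geq n_0$. For such $n$, the cycles $Z^n$ of $C_f$ form a syzygy of the boundaries $B^{n+1}$, and $B^n$ is a summand of $Z^n$. Hence $B^n$ is a summand of arbitrarily high syzygies. As $A_f$ has finite global dimension, $B^n$ is projective. Then so is $C^n_f/B^n$, being an extension of $B^{n+1}$ by $H^n(C_f)$.

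The dual complex is $\Hom_A(C,A)\cong\Hom_{A\otimes kG}(L,A\otimes\nu T)$, where $\nu$ is the Nakayama functor. In large degrees $\nu T$ is a shift of an injective resolution of a finite-dimensional module, so the same argument applies to the dual complex. A map between finitely generated projective modules has projective cokernel if and only if its dual does. This takes care of the differentials of $C$ in all very negative degrees. Only finitely many differentials remain, and the claim follows after inverting one more element.

By the claim, $H^n(C\otimes_AW)=H^n(C_f)\otimes_AW$ is an exact functor of the $A_f$-module $W$. Choose $a\in k^j$ with $f(a)\neq0$. Let $W_i$ be the quotient of $A$ by $(\lambda_i-a_i)^2$ and the elements $\lambda_l-a_l$ for $l\neq i$. There is an exact sequence of complexes
\[
0\to L_a\to L\otimes_AW_i\to L_a\to0\,.
\]
By \eqref{tate}, its connecting morphism $\kappa_i\colon L_a\to\Sigma L_a$ is $X$-ghost in $\stmod kG$. On the other hand, $\kappa_i$ is the derivative of the differential of $L$ with respect to $\lambda_i$. Up to sign, it is therefore the morphism $\iota x_0\epsilon$ on the factor $K(y_i)$, tensored with the identity on all other factors. So the composition of $\kappa_1,\ldots,\kappa_j$ is $\pm\theta(x_0^j)$.
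\end{proof}

It remains to see that this composition is non-zero. Only finitely many degrees of cohomology enter.

\begin{lemma}\label{nonzero}
Let $M\neq0$ be a module and $j\geq1$. If a sequence $y_1,\ldots,y_j,x$ in $R^e$ is regular on $\Ext^*_{kG}(M,M)$ up to degree $3je$, then the morphism $\theta(x^j)$ on $\kos M{\mathbf y}$ is non-zero in $\stmod kG$.
\end{lemma}
\begin{proof}
Set $M_i\coloneqq\kos{M}{(y_1,\ldots,y_i)}$ and $E_i\coloneqq\Hom^*_{\Db(kG)}(M_i,M_i)$. Let $\theta_i\in E_i$ be the morphism $\theta(x^{2j})$ on $M_i$, and put $D_i\coloneqq3je-ie$. Note that
\[
|\theta_i|=2je-i(e-1)\leq D_i\,.
\]
We show by induction on $i$ that $y_{i+1},\ldots,y_j$ is regular on $E_i$ up to degree $D_i$, and that $\theta_i\notin(y_{i+1},\ldots,y_j)E_i$.

For $i=0$, the class of $\id_M$ in $E_0/(\mathbf y)E_0$ is non-zero for degree reasons. Multiplication by $x$ is injective on this quotient up to degree $3je$, so the class of $x^{2j}\id_M$ is non-zero too.

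Let $i>0$, and write $E=E_{i-1}$, $\overline E=E/y_iE$ and $F=\Hom^*_{\Db(kG)}(M_i,M_{i-1})$. The triangle defining $M_i$ yields exact sequences
\begin{gather*}
0\to\overline E^{\,n+e-1}\xrightarrow{\epsilon^*}F^n\to E^n\xrightarrow{y_i}E^{n+e}\,,\\
F^{n-e}\xrightarrow{y_i}F^n\xrightarrow{\iota_*}E_i^n\to F^{n+1-e}\xrightarrow{y_i}F^{n+1}\,.
\end{gather*}
For $n\leq D_i=D_{i-1}-e$, the map $\epsilon^*$ is bijective by the induction hypothesis. In particular $y_i$ annihilates $F^n$ for these $n$. The second sequence therefore becomes an $R$-linear exact sequence
\[
0\to\overline E^{\,n+e-1}\to E_i^n\to\overline E^{\,n}\to0\qquad\text{for }n\leq D_i\,,
\]
whose first map sends the class of $\theta_{i-1}$ to $\pm\theta_i$. The sequence $y_{i+1},\ldots,y_j$ is regular on $\overline E$ up to degree $D_{i-1}$. Now Lemma~\ref{truncated_basic}(2) completes the induction.

Thus $\theta_j\neq0$ in $\Db(kG)$. Ordinary and Tate Ext groups of modules agree in positive degrees, and the comparison map is onto in degree zero. The cohomology of $M_j$ lies in degrees $0,\ldots,j(e-1)$, so the five lemma shows that $E_j^n$ maps injectively to the stable category for $n>j(e-1)$. This applies to $|\theta_j|=j(e+1)$. Finally, $\theta_j=x^j\theta(x^j)$, so $\theta(x^j)$ is non-zero in $\stmod kG$.
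\end{proof}

The two lemmas together give the general lower bound.

\begin{theorem}\label{truncated_leq_Rdim}
Let $G$ be a finite group scheme, $M\neq0$ a $kG$-module and $j\geq1$. If $x_0,\ldots,x_j\in R^e$ is regular on $\Ext^*_{kG}(M,M)$ up to degree $3je$, then
\[
\Rdim(\stmod kG)\geq j\,.
\]
\end{theorem}
\begin{proof}
The hypothesis is preserved by field extension, so we may assume $k$ is infinite. Given $X\in\stmod kG$, choose $\mathbf y$ as in Lemma~\ref{generic_ghost}. By Lemma~\ref{truncated_basic}(1), the sequence $y_1,\ldots,y_j,x_0$ is regular up to degree $3je$. So $\theta(x_0^j)$ is a composition of $j$ ghost maps, and it is non-zero by Lemma~\ref{nonzero}. The ghost lemma gives $\level^X(\kos M{\mathbf y})>j$.
\end{proof}

\section{Groups of class two}

Let $V=\BF_p^d$ and let $B_1,\ldots,B_b$ be alternating bilinear forms on $V$. Choose bilinear forms $B_l^+$ with $B_l(v,w)=B_l^+(v,w)-B_l^+(w,v)$, and identify $\BF_p$ with the $p$-torsion of the circle $\BR/\BZ$. We obtain a compact Lie group $\widetilde G=V\times(\BR/\BZ)^b$ with multiplication
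\[
(v,\tau)(w,\tau')=\bigl(v+w,\ \tau+\tau'+(B_l^+(v,w))_l\bigr)\,.
\]
Let
\[
G\coloneqq\{(v,\tau)\in\widetilde G\mid p^2\tau=0\}\,.
\]
This is a central extension of $V$ by $(\BZ/p^2)^b$, with commutators given by the forms $B_l$. Using $\BZ/p^2$ in place of $\BZ/p$ keeps the forms themselves from appearing as relations in cohomology.

Call a subspace of $V$ \emph{isotropic} if all $B_l$ vanish on it. An abelian subgroup of $G$ has isotropic image in $V$. Hence
\begin{equation}\label{rank_bound}
p\text{-rank of }G\ \leq\ b+\max\{\dim W\mid W\subseteq V\text{ isotropic}\}\,.
\end{equation}

\subsection{Choice of the forms}

We need forms of large rank without large isotropic subspaces. The counting argument is that of \cite{Olshanskii}, with one block of the forms prescribed.

\begin{lemma}\label{forms}
Let $t\geq6$. Set $u=\lfloor(t^2-5t)/4\rfloor$, $b=2t$ and $d=2u+b-1$. There are alternating forms $B_1,\ldots,B_b$ on $\BF_p^d$ such that
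\begin{enumerate}
\item every non-trivial linear combination of the $B_l$, with coefficients in any extension field, has rank at least $u$;
\item there is no isotropic subspace of dimension $2t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $V=V_1\oplus V_2$, with bases $v_1,\ldots,v_u$ and $w_1,\ldots,w_{u+b-1}$. Set $B_l(v_i,w_h)=1$ if $h=i+l-1$, and $B_l(v_i,w_h)=0$ otherwise. The $V_1\times V_2$ block of $\sum\alpha_lB_l$ is the matrix of multiplication by the polynomial $\sum\alpha_lT^{l-1}$ on polynomials of degree less than $u$. It has rank $u$ when $\alpha\neq0$, so (1) holds however the forms are completed.

Choose the restrictions of the $B_l$ to $V_1$ and to $V_2$ independently and uniformly at random. Let $W\subseteq V$ have dimension $2t$. One of the projections of $W$ has dimension at least $t$, say the projection $W_1$ to $V_1$. Once the restrictions to $V_2$ are fixed, there is at most one value of $B_l|_{W_1}$ for which $B_l$ vanishes on $W$. Hence $W$ is isotropic with probability at most $p^{-bt(t-1)/2}=p^{-t^2(t-1)}$. There are at most $p^{2td}$ subspaces $W$, and $2d<t(t-1)$. So (2) holds with positive probability.
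\end{proof}

\subsection{Cohomology in low degrees}

We set $e=1$ if $p=2$, and $e=2$ otherwise.

\begin{proposition}\label{low_degrees}
Assume $k$ is infinite, and that every non-trivial linear combination of $B_1,\ldots,B_b$ over $\bar k$ has rank at least $u$. Set $m=\lceil\log_2u\rceil$ and $n=b(m+1)$. If $j\geq1$ satisfies
\[
2n+7j+1\leq u\,,
\]
then there are $x_0,\ldots,x_j\in H^e(G,k)$ that are regular on $H^*(G,k)$ up to degree $6j$.
\end{proposition}
\begin{proof}
Cohomology has coefficients in $k$. Let $a_1,\ldots,a_d$ be the standard basis of $H^1(V)$. Put $y_i=a_i$ if $p=2$, and let $y_i=\beta a_i$ be the Bockstein if $p$ is odd. Set $S=k[y_1,\ldots,y_d]$. Then $H\coloneqq H^*(V)$ is $S$ for $p=2$, and $S\otimes\Lambda(a_1,\ldots,a_d)$ for odd $p$. We write $\phi^i y=(y_1^{p^i},\ldots,y_d^{p^i})$ and
\[
\zeta_{l,i}\coloneqq B_l(\phi^iy,y)\quad(i\geq1)\,,\qquad
\eta_{l,i}\coloneqq B_l(\phi^iy,a)\quad(i\geq0)\,.
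\]
The classes $\eta_{l,i}$ are used only for odd $p$.

\smallskip
\emph{Step 1: The relations.}
The space $B\widetilde G$ is the homotopy fiber of the map $BV\to K(\BZ^b,3)$ given by the integral Bocksteins of the classes $B_l^+(a,a)\in H^2(V,\BF_p)$. Set $P_0\coloneqq H^*(K(\BZ^b,3))$. By the calculations of Serre and Cartan, see \cite{McCleary}, the ring $H^*(K(\BZ,3))$ has the following description in terms of its fundamental class $\xi$.
\begin{itemize}
\item For $p=2$ it is polynomial on $\xi,\ \Sq^2\xi,\ \Sq^4\Sq^2\xi,\ \ldots$.
\item For odd $p$ it is the tensor product of the exterior algebra on the classes $\xi_i=\mathcal P^{p^{i-1}}\cdots\mathcal P^1\xi$ with $i\geq0$, and the polynomial algebra on the classes $\beta\xi_i$ with $i\geq1$.
\end{itemize}
The $l$th fundamental class maps to the Bockstein of $B_l^+(a,a)$, which is $\zeta_{l,1}$ for $p=2$ and $\eta_{l,0}$ for odd $p$. By the Cartan formula, the polynomial generators of $P_0$ map to the $\zeta_{l,i}$ and the exterior generators map to the $\eta_{l,i}$. The generators with $i>m$ have degree greater than $2^{m+1}>6j+1$.

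\smallskip
\emph{Step 2: The degeneracy locus.}
Let $\Delta\subseteq\bar k^d$ be the closed set of points $v$ at which the $n$ linear forms $B_l(\phi^iv,-)$, for $1\leq l\leq b$ and $0\leq i\leq m$, are linearly dependent. We claim that
\begin{equation}\label{degeneracy}
\dim\Delta\leq d-u+n-1\,.
\end{equation}
Fix a non-zero vector $(\alpha_{l,i})\in\bar k^n$ and set $B^{(i)}=\sum_l\alpha_{l,i}B_l$. Let $i_0$ be minimal with $B^{(i_0)}\neq0$. After the substitution $w=\phi^{i_0}v$, which preserves dimensions, the equation $\sum_iB^{(i)}(\phi^iv,-)=0$ has constant Jacobian matrix $B^{(i_0)}$. This matrix has rank at least $u$, so the solution set has dimension at most $d-u$. Letting $\alpha$ vary in $\mathbb P^{n-1}$ proves \eqref{degeneracy}.

Let $\boldsymbol\zeta$ be the sequence of the $bm$ polynomials $\zeta_{l,i}$ with $i\leq m$. The differential of $\zeta_{l,i}$ at $v$ is $B_l(\phi^iv,-)$, so away from $\Delta$ the zero set of $\boldsymbol\zeta$ has codimension $bm$. By \eqref{degeneracy} and $u\geq2n$, the set $\Delta$ has larger codimension. Hence $\boldsymbol\zeta$ is a regular sequence in $S$. As $k$ is infinite and $j+1\leq d-bm$, we can extend it to a regular sequence $\boldsymbol\zeta,x_0,\ldots,x_j$, where the $x_i$ are linear forms in $y$.

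\smallskip
\emph{Step 3: Freeness in low degrees.}
Let $P\coloneqq P_0[X_0,\ldots,X_j]$ act on $H$, with $X_i$ acting as $x_i$. We claim that
\begin{equation}\label{tor_vanishing}
\Tor_1^P(H,k)\text{ vanishes in internal degrees at most }6j+1\,.
\end{equation}
In this range we may omit the generators of $P_0$ with $i>m$. For $p=2$ the claim then follows from Step~2.

Let $p$ be odd. Set $\overline S\coloneqq S/(\boldsymbol\zeta,x_0,\ldots,x_j)$, a Cohen--Macaulay ring of dimension $d-bm-j-1$. The classes $\eta_{l,i}$ with $i\leq m$ are linear in $a$, so they define a map $\eta\colon\overline S^{\,n}\to\overline S^{\,d}$. Let $I$ be its ideal of maximal minors. The zero set of $I$ lies in $\Delta$, so
\[
\grade I\geq(d-bm-j-1)-(d-u+n-1)\geq u-2n-j\geq6j+1\,.
\]
Resolve $k$ by the Koszul complex on the polynomial generators and the divided power complex on the exterior generators. Since $\boldsymbol\zeta,x_0,\ldots,x_j$ is regular on $H$, the Tor groups in question are the homology of the direct sum, over $w\geq0$, of the complexes
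\[
0\to\Gamma^w(\overline S^{\,n})\to\Gamma^{w-1}(\overline S^{\,n})\otimes\Lambda^1(\overline S^{\,d})\to\cdots\to\Lambda^w(\overline S^{\,d})\to0
\]
with differential induced by $\eta$. The $w$th complex consists of free $\overline S$-modules, has length $w$, and lives in internal degrees at least $w$. At a prime not containing $I$, the map $\eta$ is split injective, so the exterior algebra of its target is free over that of its source and the complex is acyclic. By the acyclicity lemma \cite{Peskine/Szpiro}, the $w$th complex is acyclic whenever $w\leq\grade I$. This proves \eqref{tor_vanishing}.

\smallskip
\emph{Step 4: The cohomology of $\widetilde G$.}
By \eqref{tor_vanishing}, a minimal free cover of $H$ over $P$ is bijective in degrees at most $6j+1$. Hence $x_0,\ldots,x_j$ is regular on $H\otimes_{P_0}k$ up to degree $6j+1$, and $\Tor_1^{P_0}(H,k)$ lives in internal degrees at least $6j+2$. The augmentation ideal of $P_0$ starts in degree $3$. So for $s\geq1$ the group $\Tor_s^{P_0}(H,k)$ lives in internal degrees at least $6j+2+3(s-1)$, and thus in total degrees at least $6j+1$. The Eilenberg--Moore spectral sequence
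\[
\Tor^{P_0}(H,k)\Longrightarrow H^*(B\widetilde G)
\]
converges, as $K(\BZ^b,3)$ is simply connected; see \cite{McCleary}. It shows that the ring map $H\otimes_{P_0}k\to H^*(B\widetilde G)$ is bijective in degrees at most $6j$. So $x_0,\ldots,x_j$ is regular on $H^*(B\widetilde G)$ up to degree $6j$.

\smallskip
\emph{Step 5: The cohomology of $G$.}
The map $\chi(v,\tau)=p\tau$ is a surjective homomorphism $\widetilde G\to(\BR/\BZ)^b$, and $G$ is the kernel of $p\chi$. Thus $BG\to B\widetilde G$ is a principal torus bundle whose Chern classes are divisible by $p$. By the Gysin sequences, $H^*(G)$ is a free $H^*(B\widetilde G)$-module, with a basis in non-negative degrees. So the sequence is regular on $H^*(G)$ up to degree $6j$ as well.
\end{proof}

\begin{theorem}\label{lower_bound}
There is an absolute constant $r_0$ such that for each $r\geq r_0$ and each field $k$ of characteristic $p$ there is a $p$-group $G$ of class two and $p$-rank $r$ with
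\[
\Rdim(\stmod kG)\geq r^2/500\,.
\]
\end{theorem}
\begin{proof}
We may assume $k$ is infinite. Set $t=\lfloor r/4\rfloor$, and let $G$ be the group defined by the forms of Lemma~\ref{forms}. It has class two, and its $p$-rank is less than $4t$ by \eqref{rank_bound}. In the notation of Proposition~\ref{low_degrees} we have $u=r^2/64-O(r)$ and $n=O(r\log r)$, with constants independent of $p$. So
\[
j\coloneqq\lfloor(u-2n-1)/7\rfloor=r^2/448-O(r\log r)
\]
is at least $r^2/500$ for large $r$. Since $3je\leq6j$, Proposition~\ref{low_degrees} and Theorem~\ref{truncated_leq_Rdim} with $M=k$ give $\Rdim(\stmod kG)\geq j$. Multiplying $G$ by an elementary abelian $p$-group makes the rank exactly $r$, and does not lower the dimension by Section~\ref{sec:dense}.
\end{proof}

\section{Groups of bounded class}

Let $P$ be a non-trivial finite $p$-group of class at most $c$. Let $s$ be its \emph{sectional rank}, that is, the largest rank of an elementary abelian subquotient. We write $[x,y]=x^{-1}y^{-1}xy$, and $\gamma_i$ for the terms of the lower central series. We use the Hall--Petresco congruence \cite[III.9.4]{Huppert}:
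\begin{equation}\label{hall}
(xy)^p\equiv x^py^p\mod\gamma_2(U)^p\,\gamma_p(U)\,,\qquad\text{where }U=\langle x,y\rangle\,.
\end{equation}

\subsection{Weights}

Set $\omega(1)=\infty$, and for $x\neq1$ define
\[
\omega(x)\coloneqq\min\Bigl\{1,\ \frac{\omega(x^p)}p,\ \min_{y\in P}\frac{\omega([x,y])}3\Bigr\}\,.
\]
This is a valid recursion, since $x^p$ and $[x,y]$ lie lower than $x$ in a chief series. For real $\nu>0$ let $P_\nu$ be the set of elements with $\omega(x)\geq\nu$, and define $P_{>\nu}$ similarly. For $\nu\leq1$, an element $x$ lies in $P_\nu$ if and only if $x^p\in P_{p\nu}$ and $[x,y]\in P_{3\nu}$ for all $y\in P$.

\begin{lemma}\label{weights}
The following hold.
\begin{enumerate}
\item Each $P_\nu$ is a normal subgroup, and $\fg_\nu\coloneqq P_\nu/P_{>\nu}$ is elementary abelian.
\item Taking $p$th powers induces linear maps $\pi\colon\fg_\nu\to\fg_{p\nu}$.
\item The map $\pi$ is injective on $\fg_\nu$ unless $\nu=3^{-l}$ for some $0\leq l<c$.
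\end{enumerate}
\end{lemma}
\begin{proof}
The function $\omega$ is invariant under conjugation, and $P_\nu=1$ for $\nu>1$. Let $\nu\leq1$, and assume by induction that $P_\mu$ is a subgroup for all $\mu\geq2\nu$. Take $x,y\in P_\nu$ and set $U=\langle x,y\rangle$. Both elements are central modulo $P_{3\nu}$, hence so is $xy$. Moreover $\gamma_2(U)^p\subseteq P_{3p\nu}$ and $\gamma_p(U)\subseteq P_{3^{p-1}\nu}$. As $3^{p-1}>p$, the congruence \eqref{hall} gives
\[
(xy)^p\equiv x^py^p\mod P_{>p\nu}\,.
\]
Hence $xy\in P_\nu$. This proves (1) and (2).

For (3), call $x\neq1$ \emph{terminal} if $\omega(x^p)>p\,\omega(x)$. Let $x$ be terminal with $\nu=\omega(x)<1$. By the definition of $\omega$, there is $y$ such that $x'=[x,y]$ has weight $3\nu$. We show that $x'$ is terminal. For $U=\langle x,x'\rangle$ one has $\gamma_2(U)\subseteq P_{9\nu}$. So $\gamma_2(U)^p\subseteq P_{9p\nu}$ and $\gamma_p(U)\subseteq P_{3^p\nu}$, and both lie in $P_{>3p\nu}$. Then \eqref{hall} gives
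\[
[x^p,y]=x^{-p}(xx')^p\equiv(x')^p\mod P_{>3p\nu}\,.
\]
The left side has weight at least $3\,\omega(x^p)>3p\nu$, so $x'$ is terminal.

Repeating this, we reach after $l$ steps a non-trivial element of $\gamma_{l+1}(P)$ of weight $3^l\nu=1$. Hence $\nu=3^{-l}$ and $l<c$.
\end{proof}

\subsection{The associated graded algebra}

Choose a homogeneous Jordan basis for the nilpotent operator $\pi$ on $\bigoplus_\nu\fg_\nu$. This gives elements $g_1,\ldots,g_n\in P$ and powers $q_1,\ldots,q_n$ of $p$ such that the classes of the $g_i^{p^a}$ with $p^a<q_i$ form a basis, and $\omega(g_i^{q_i})>q_i\,\omega(g_i)$. In particular, $\prod q_i=|P|$.

Set $h_i\coloneqq q_i\,\omega(g_i)$. The class of $g_i^{q_i/p}$ lies in the kernel of $\pi$. By Lemma~\ref{weights}(3), each $h_i$ is one of the numbers $3^{-l}p$ with $0\leq l<c$, and each of these occurs at most $s$ times. Therefore
\begin{equation}\label{heights}
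n\leq cs\,,\qquad\sum_ih_i<\tfrac32\,ps\,,\qquad h\coloneqq\min_ih_i\geq3^{1-c}p\,.
\end{equation}

Let $F^\nu\subseteq kP$ be the span of all products $(x_1-1)\cdots(x_m-1)$ with $m\geq0$, $x_i\in P$ and $\sum\omega(x_i)\geq\nu$. This is a multiplicative filtration by ideals, with $F^0=kP$. It has finitely many jumps and ends in zero, since the augmentation ideal is nilpotent.

\begin{lemma}\label{graded}
There is an isomorphism of graded algebras
\[
\gr kP\cong k[Y_1,\ldots,Y_n]/(Y_1^{q_1},\ldots,Y_n^{q_n})\,,\qquad|Y_i|=\omega(g_i)\,.
\]
In particular $F^{>\ell}=0$, where $\ell\coloneqq\sum_ih_i$.
\end{lemma}
\begin{proof}
The assignment $x\mapsto x-1$ induces additive maps $\fg_\nu\to\gr^\nu kP$, and their images generate $\gr kP$. These maps take $\pi$ to the $p$th power map, because $x^p-1=(x-1)^p$. For $x,y\neq1$ we have $xy-yx=yx([x,y]-1)$ and $\omega([x,y])>\omega(x)+\omega(y)$, so $\gr kP$ is commutative. Hence sending $Y_i$ to the class of $g_i-1$ defines a surjection from the truncated polynomial algebra. Both algebras have dimension $|P|$.
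\end{proof}

\begin{proposition}\label{upper_bound}
One has $\Rdim(\Db(kP))<2(c+3^c)s$.
\end{proposition}
\begin{proof}
Let $X$ be the direct sum of the finitely many distinct modules $kP/F^{>\nu}$. Let $M$ be a module, filtered by the submodules $F^\nu M$.

In the minimal graded resolution of $k$ over $k[Y_i]/(Y_i^{q_i})$, the generator in homological degree $m$ has degree at least $(m-1)h_i/2$. By Lemma~\ref{graded} and the K\"unneth formula, $\Tor_m^{\gr kP}(k,k)$ lives in degrees at least $(m-n)h/2$. The same holds for $\Tor_m^{\gr kP}(k,\gr M)$, since $\gr M$ is built from copies of $k$ in non-negative degrees.

The filtrations are finite, so a minimal graded resolution of $\gr M$ lifts to a filtered free resolution $Q\to M$, in which $Q_m$ has a basis in filtration degrees at least $(m-n)h/2$. As $F^{>\ell}M=0$, this quasi-isomorphism factors as
\[
Q\to Q/F^{>\ell}Q\to M\,.
\]
So $M$ is a summand of $Q/F^{>\ell}Q$ in the derived category. Each term of this complex is a direct sum of summands of $X$. Its $m$th term is zero unless $(m-n)h/2\leq\ell$, and by \eqref{heights} this inequality forces
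\[
m\leq n+2\ell/h<(c+3^c)s\,.
\]
Hence $\level^X(M)\leq(c+3^c)s$.

A bounded complex is an extension of its shifted boundaries by its cycles, and both are complexes with zero differential. So its level is at most $2(c+3^c)s$.
\end{proof}

For abelian $P$ one has $s=r$, and this bound is linear in the rank. So class two is the smallest class in which quadratic growth can occur.

\begin{proof}[Proof of Theorem~\ref{intro:main}]
Part (1) is Theorem~\ref{lower_bound}. For (2), let $P$ be a Sylow $p$-subgroup of $G$. If $P$ is trivial, then $kG$ is semisimple and there is nothing to show. Otherwise we use the following theorem of Thompson \cite[III.12.3]{Huppert} for odd $p$ and of Mann \cite{Mann} for $p=2$: a finite $p$-group whose abelian normal subgroups have at most $r$ generators has at most $r^2+r(r+1)/2$ generators. Applied to the subgroups of $P$, it gives $s\leq2r^2$. By Section~\ref{sec:dense} and Proposition~\ref{upper_bound},
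\[
\Rdim(\stmod kG)\leq\Rdim(\Db(kG))\leq\Rdim(\Db(kP))\leq4(c+3^c)\,r^2\,.\qedhere
\]
\end{proof}

\end{document}
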